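# The Gromov–Vaserstein problem for all semisimple groups and all vector bundles

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every null-homotopic holomorphic map from a Stein manifold of dimension $d\ge1$ to a connected complex semisimple group is a product of $d+3$ holomorphic maps taking values alternately in two opposite maximal unipotent subgroups. For $\mathrm{SL}_2$ this number is optimal in every dimension. We also solve the Hultgren–Wold problem on unipotent factorization of holomorphic vector bundle automorphisms in every rank. The main tool is a normal generation theorem for holomorphic gauge groups.

## 1. Introduction

Complex spaces are reduced, second countable and finite dimensional. A section of a bundle of groups is *null-homotopic* if it is homotopic to the unit section through continuous sections. Every product of unipotent sections is null-homotopic.

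### Previous results

Gromov [Gr] asked whether every holomorphic map $\mathbb C^d\to \mathrm{SL}_n(\mathbb C)$ is a finite product of holomorphic maps into unipotent subgroups. The continuous analogue is due to Vaserstein [Va]. See [HK] for a survey.

* **Groups.** Ivarsson and Kutzschebauch [IK1] factorized null-homotopic maps from Stein spaces to $\mathrm{SL}_n$. The symplectic groups were treated in [IKL, Sc, HKT]. For orthogonal groups, Huang and Tran [HT] recently proved the continuous version. The holomorphic problem remained open for general orthogonal groups and for the exceptional groups.
* **Bundles.** Hultgren and Wold [HW] factorized continuous vector bundle automorphisms and posed the holomorphic problem. Ioniţă and Kutzschebauch [IoK] solved it in rank $2$.
* **Number of factors.** For $\mathrm{SL}_2$ the optimal number is $4$ in dimension $1$ and $5$ in dimension $2$ [IK2]. In higher dimensions a non-explicit bound exists [IK1], and work of Phillips and Brudnyi gives a lower bound of about $d/3$ in the continuous problem [HK, §5]. To my knowledge, no explicit upper bound for $\mathrm{SL}_2$ was known for $d\ge3$.

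### New results

**Theorem A.** *Let $G$ be a connected complex semisimple group, and let $U^\pm$ be the unipotent radicals of two opposite Borel subgroups. Let $X$ be a Stein space of dimension $d\ge1$. Put $K=d+3$ if $X$ is normal (for example smooth) or $d$ is odd, and $K=d+4$ otherwise. Then every null-homotopic holomorphic map $f:X\to G$ is a product*
$$f=u_1u_2\cdots u_K$$
*of holomorphic maps, with $u_i:X\to U^+$ for odd $i$ and $u_i:X\to U^-$ for even $i$.*

**Theorem B.** *Let $G=\mathrm{SL}_2(\mathbb C)$. For every $d\ge1$ there is a Stein manifold of dimension $d$ on which $d+2$ factors do not suffice. For every even $d\ge4$ there is a reducible Stein space of dimension $d$ on which $d+3$ factors do not suffice.*

Thus $d+3$ is the best bound for Stein manifolds that holds for all $G$. We do not determine the optimum for individual groups of higher rank.

A *simple group bundle* $\mathcal G\to X$ is a holomorphic bundle with fibre $G$ and structure group $\operatorname{Aut}G$, where $G$ is a connected complex group with simple Lie algebra $\mathfrak g$. Let $\Gamma_0$ be its group of null-homotopic holomorphic sections.

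**Theorem C.** *Let $\mathcal G$ be a simple group bundle over a Stein space $X$. Let $a_1,\dots,a_l\in\Gamma_0$, and suppose that at each $x\in X$ some $a_j(x)$ is non-central. Then $a_1,\dots,a_l$ generate $\Gamma_0$ as a normal subgroup. No topological closure is taken.*

**Corollary D.** *Let $X$ be a Stein space.*

1. *Let $V\to X$ be a holomorphic vector bundle of any rank. Every null-homotopic holomorphic section of $\mathrm{SL}(V)$ is a product of transvections $\mathrm{id}+v\otimes\lambda$, where $v,\lambda$ are holomorphic sections of $V,V^*$ with $\lambda(v)=0$. The number of factors is bounded in terms of $\dim X$ and the rank.*
2. *For every simple group bundle, each element of $\Gamma_0$ is a finite product of exponentials of holomorphic sections of $\operatorname{Lie}\mathcal G$.*
3. *The group $\Gamma_0$ is generated by unipotent sections if and only if there are finitely many unipotent holomorphic sections that are nowhere simultaneously equal to $1$.*

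### Method

We start from the key step in Voronetsky's proof of nilpotency of $\mathrm K_1$ [Vo, §§6, 9], his version of Bak's localization–completion method. If $y$ is elementary only after localization, and $h$ is *colocalized* at the same place, then $[h,y]$ is globally elementary. Other elements are handled by splitting them into colocalized pieces.

In §2 we apply this mechanism to normal subgroups of continuous sections, with compact support playing the role of colocalization. To pass to holomorphic sections we construct sprays from Goldman's twist flows [Go]. Such flows have also been used to prove the Oka property of character varieties [ADGWX]. The exact number of factors comes from comparing the fibres of the product map for $\mathrm{SL}_2$ with the loop space $\Omega S^3$.

### Quoted results

Besides standard Lie theory and topology, we use the following.

**(T1) Oka principle** (Gromov, Forstnerič–Prezelj; see [F, Theorem 8.3]). Let $Z\to X$ be a holomorphic submersion onto a Stein space. Suppose that $X$ has a finite analytic stratification with smooth strata such that, locally over each stratum, finitely many complete vertical holomorphic vector fields span the vertical tangent bundle. Then every continuous section is homotopic to a holomorphic one. For $Z=X\times G$, the homotopy can be fixed on a closed subvariety where the section is already holomorphic.

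**(T2) Uniform homotopies** ([HW, §2], extending Calder–Siegel). Consider a bundle of compact connected semisimple groups over a finite dimensional, locally finite CW complex, with the Killing metric on the fibres. Every null-homotopic section has a null-homotopy $k_t$ such that the paths $t\mapsto k_t(x)$ are equicontinuous.

**(T3) Topology of Stein spaces.** A Stein space $X$ has the homotopy type of a CW complex of dimension at most $\dim_{\mathbb C}X$ [Ha]. If a sheaf $\mathcal F$ of abelian groups is locally constant on the strata of a complex analytic stratification, then $H^q(X;\mathcal F)=0$ for $q>\dim_{\mathbb C}\operatorname{supp}\mathcal F$ [KS, Theorem 10.3.8]. For singular $X$, push forward by a proper injective holomorphic map to some $\mathbb C^N$.

**(T4) Generic triviality** [Ve, Corollaire 5.1]. A morphism of complex algebraic varieties is a topological fibre bundle over a dense Zariski open subset of the target.

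**(T5) Normality** [Ta]. If $G$ is simple, simply connected and of rank at least $2$, the subgroup $E(R)$ generated by the root subgroups is normal in $G(R)$ for every commutative ring $R$.

## 2. Continuous normal generation

Let $\mathcal G$ and $a_1,\dots,a_l$ be as in Theorem C. Let $\mathcal C_0$ be the group of null-homotopic continuous sections, and let $N$ be the normal closure of the $a_j$ in $\mathcal C_0$.

**Proposition 2.1.** $N=\mathcal C_0$.

Put $m_0=4\dim G$. For $a\in G$ define
$$\mu_a:G^{m_0}\to G,\qquad \mu_a(g)=\prod_{i=1}^{m_0}g_i\,a^{(-1)^i}g_i^{-1}.$$

**Lemma 2.2.** *If $a$ is non-central, every $y\in G$ is the image of a point at which $\mu_a$ is a submersion.*

*Proof.* Let $C$ be the conjugacy class of $a$. The Zariski closures of $(C^{-1}C)^k$ form an increasing chain of irreducible varieties. Once two consecutive terms agree, the chain is constant, so it is constant from $k=\dim G$ on. Its limit is a non-trivial connected closed normal subgroup, hence equals $G$.

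The product with $2\dim G$ factors is therefore dominant. The image of its submersive locus contains a dense Zariski open set $O$, and $O\cdot O=G$. ∎

Choose a maximal torus $T$, opposite unipotent subgroups $U^\pm$ normalized by it, and a compatible compact form $G_c$ with Lie algebra $\mathfrak k$. Reduce the structure group continuously to its maximal compact subgroup $\operatorname{Aut}G_c$. In this section, *chart* means a continuous trivialization respecting this reduction. Fix a regular element $t_0\in T$ and a representative $n_0$ of a Coxeter element.

Call an open set $O\subset X$, equipped with a chart, *good of index $j$* if for each $y\in\{t_0,n_0\}$ there is a null-homotopic continuous map $g:O\to G^{m_0}$ with
$$\mu_{a_j(x)}(g(x))=y\qquad(x\in O).$$
By Lemma 2.2 and the implicit function theorem, every point has a good neighbourhood.

Since $X$ is finite dimensional, it has a locally finite cover by relatively compact good sets $O_\lambda$ that splits into finitely many families $\Lambda_1,\dots,\Lambda_r$ of pairwise disjoint sets. For example, take the open vertex stars in the barycentric subdivision of a fine triangulation. Splitting further, we may assume that the index $j$ is constant in each family. Choose a partition of unity $(\varphi_\lambda)$ with compact supports $C_\lambda\subset O_\lambda$.

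We use the following *cut-off construction*. Suppose that for each $\lambda\in\Lambda_k$ we have a map $g:O_\lambda\to G$ with a homotopy $g^t$ from $1$ to $g$. Choose $\chi_\lambda:O_\lambda\to[0,1]$ with compact support and equal to $1$ on $C_\lambda$. The maps $x\mapsto g^{\chi_\lambda(x)}(x)$, extended by $1$, define an element of $\mathcal C_0$ that agrees with the given maps on all these $C_\lambda$.

**Lemma 2.3 (colocalization).** *Let $y\in\{t_0,n_0\}$, and let $h\in\mathcal C_0$ equal $1$ outside $\bigcup_{\lambda\in\Lambda_k}C_\lambda$. The section that equals $[h,y]=hyh^{-1}y^{-1}$ in the chart of each $O_\lambda$, $\lambda\in\Lambda_k$, and equals $1$ elsewhere, belongs to $N$.*

*Proof.* Apply the cut-off construction to the maps $g$ in the definition of goodness. This gives $\hat g\in\mathcal C_0^{m_0}$ such that $\hat y=\mu_{a_j}(\hat g)\in N$ equals $y$ on each $C_\lambda$, $\lambda\in\Lambda_k$. The section in question is $[h,\hat y]\in N$. ∎

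*Proof of Proposition 2.1.* Let $D\subset\mathfrak g$ be the union of $i\mathfrak k$ and a small ball about $0$ in $\mathfrak k$. It is star-shaped and invariant under $\operatorname{Aut}G_c$. The set $\exp D$ lies in the big cell $U^-TU^+$; for $i\mathfrak k$ this follows from the Iwasawa decomposition. Since $D$ is contractible, we can write
$$\exp\xi=u^-(\xi)\exp H(\xi)\,u^+(\xi)\qquad(\xi\in D),$$
with $u^\pm:D\to U^\pm$ and $H:D\to\operatorname{Lie}T$ continuous and $H(0)=0$.

The map $v\mapsto[v,t_0]$ is an automorphism of the variety $U^\pm$, and $1-\operatorname{Ad}n_0$ is invertible on $\operatorname{Lie}T$. Hence there are continuous maps $h_1,h_2,h_3:D\to G$ with $h_i(0)=1$ and
$$\exp\xi=[h_1(\xi),t_0]\,[h_2(\xi),n_0]\,[h_3(\xi),t_0].\tag{2.1}$$

Let $\xi$ be a continuous section of $\operatorname{Lie}\mathcal G$ with values in $D$, and put $\psi_k=\sum_{\lambda\in\Lambda_k}\varphi_\lambda$. In the charts of the family $\Lambda_k$, the expression $h_i(\psi_k\xi)$ defines a section supported in the corresponding $C_\lambda$. It is null-homotopic through $h_i(t\psi_k\xi)$. By (2.1) and Lemma 2.3, $\exp(\psi_k\xi)\in N$. Therefore
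$$\exp\xi=\prod_k\exp(\psi_k\xi)\in N.$$

Finally let $f\in\mathcal C_0$. Polar decomposition gives $f=k\exp\xi$, where $\xi$ takes values in $i\mathfrak k$ and $k$ is a null-homotopic section of the bundle of compact forms. Take a null-homotopy $k_t$ as in (T2). For large $n$, every $k_{(i-1)/n}^{-1}k_{i/n}$ is the exponential of a continuous section with values in $D$. So $k\in N$, and $f\in N$. ∎

## 3. Twist flows

Write $g\cdot v=\operatorname{Ad}(g)v$, and let $\langle\,,\rangle$ be the Killing form. Define a regular map $\nabla:G\to\mathfrak g$ by
$$\langle\nabla(b),u\rangle=\operatorname{tr}(\operatorname{Ad}b\circ\operatorname{ad}u).$$
It is equivariant under $\operatorname{Aut}G$. In particular, $\exp(t\nabla(b))$ commutes with $b$.

Fix $m$. On $\mathcal U=G^m\times G^m$, with points $(a,g)$, put
$$c_i=g_ia_ig_i^{-1},\qquad p_i=c_1\cdots c_i,\qquad b_i=p_{i-1}c_ip_{i-1}^{-1},\qquad \pi(a,g)=(a,p_m).$$
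We describe a tangent vector with $\delta a=0$ and $\delta g_i=\xi_ig_i$ by the coordinates $\eta_i=p_{i-1}\cdot\xi_i$. Then
$$\delta p_m\,p_m^{-1}=\sum_i(\eta_i-b_i\cdot\eta_i).\tag{3.1}$$

Let $S=\{i_1<\dots<i_k\}\subset\{1,\dots,m\}$ and put $b_S=b_{i_k}\cdots b_{i_1}$. With products taken in increasing order, define
$$q_i=\prod_{j<i,\ j\notin S}c_j,\qquad \tilde c_i=q_ic_iq_i^{-1},\qquad r_i=\prod_{j<i,\ j\in S}\tilde c_j .$$
Induction gives $p_{i-1}=r_iq_i$. Hence $b_i=r_i\tilde c_ir_i^{-1}$, and $r_{i+1}=b_ir_i$ for $i\in S$. So $r_{m+1}=b_S$ and $p_m=b_Sq_{m+1}$.

For $t\in\mathbb C$ define $\theta_S^t:\mathcal U\to\mathcal U$ by
$$g_i\longmapsto q_i^{-1}\exp(t\nabla(b_S))\,q_i\,g_i\qquad(i\in S),$$
leaving all other coordinates fixed. This map does not change any $q_i$, and it conjugates each $\tilde c_i$, $i\in S$, by $\exp(t\nabla(b_S))$. It therefore preserves $b_S$ and $p_m$. Thus $\theta^t_S$ is a holomorphic one-parameter group preserving $\pi$. Its generator $V_S$ is the algebraic vector field
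$$\eta_i=r_i\cdot\nabla(b_S)\quad(i\in S),\qquad\eta_i=0\quad(i\notin S).$$

Under a variation $\delta b_i=b_iu_i$ we have $b_S^{-1}\delta b_S=\sum_{i\in S}r_i^{-1}\cdot u_i$. So, for $\eta=V_S$,
$$\sum_i\langle\eta_i,u_i\rangle=\delta\,\operatorname{tr}\operatorname{Ad}b_S.\tag{3.2}$$

Call a point of $\mathcal U$ *rich* if there are three disjoint intervals $I\subset\{1,\dots,m\}$ such that, for each of them, the operators $\operatorname{Ad}b_S$ with $S\subset I$ span $\operatorname{End}\mathfrak g$. The rich points form a Zariski open set $W_0$.

**Lemma 3.1.** *At a rich point, $\pi$ is a submersion and the fields $V_S$ span $\ker d\pi$.*

*Proof.* The adjoint of (3.1) is $v\mapsto(v-b_i^{-1}\cdot v)_i$. It is injective, since the $\operatorname{Ad}b_i$ generate the algebra $A=\operatorname{End}\mathfrak g$. So $\pi$ is a submersion. It remains to show that every $(u_i)\in\mathfrak g^m$ orthogonal to all the $V_S$ lies in the image of this adjoint.

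Work in $A[\varepsilon]$, where $\varepsilon^2=0$. Put $B_i=\operatorname{Ad}b_i$ and $\tilde B_i=B_i(1+\varepsilon\operatorname{ad}u_i)$, and form the products $B_S,\tilde B_S$ in decreasing order. By (3.2),
$$\operatorname{tr}\tilde B_S=\operatorname{tr}B_S\quad\text{for all }S.$$

Let $I_1>I_2>I_3$ be the three intervals. For each $j$, choose a basis of $A$ among the $B_S$ with $S\subset I_j$. Let $\alpha_j$ be the $\mathbb C[\varepsilon]$-linear automorphism of $A[\varepsilon]$ sending these $B_S$ to $\tilde B_S$. Applying the trace identity to unions of subsets of the intervals gives
$$\operatorname{tr}\big(\alpha_j(x)\alpha_k(y)\big)=\operatorname{tr}(xy)\quad(j\ne k),\qquad
\operatorname{tr}\big(\alpha_1(x)\alpha_2(y)\alpha_3(z)\big)=\operatorname{tr}(xyz).$$
The trace pairing is perfect, so the first identities force $\alpha_1=\alpha_2=\alpha_3=:\alpha$. Then
$$\operatorname{tr}\big(\alpha(x)\alpha(y)\alpha(z)\big)=\operatorname{tr}(xyz)=\operatorname{tr}\big(\alpha(xy)\alpha(z)\big),$$
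so $\alpha$ is multiplicative.

Given an index $i$, choose an interval $I_j$ not containing it. Using the sets $S\cup\{i\}$ with $S\subset I_j$, and cyclicity of the trace, we get
$$\operatorname{tr}\big(\tilde B_i\alpha(x)\big)=\operatorname{tr}(B_ix)=\operatorname{tr}\big(\alpha(B_i)\alpha(x)\big)$$
for all $x$. Hence $\tilde B_i=\alpha(B_i)$.

Now $\alpha=\mathrm{id}+\varepsilon\partial$ for a derivation $\partial$ of the matrix algebra $A$. Thus $\partial x=xY-Yx$ for some $Y\in A$, and
$$\operatorname{ad}u_i=Y-B_i^{-1}YB_i.$$
Apply a $G$-equivariant projection $A\to\operatorname{ad}\mathfrak g$. If it sends $Y$ to $\operatorname{ad}v$, then $u_i=v-b_i^{-1}\cdot v$ for all $i$. ∎

Let $W$ be the union of the translates of $W_0$ under the group generated by the flows $\theta_S^t$. It is open and invariant under $\operatorname{Aut}G$.

**Lemma 3.2.** *The map $\pi|_W$ is a submersion, and its vertical tangent bundle is spanned by finitely many complete vertical holomorphic vector fields on $W$.*

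*Proof.* It suffices to cover $W$ by finitely many translates of $W_0$, since we can then use the corresponding translates of the $V_S$.

Let $\sigma_t$, $t\in\mathbb C^q$, be the composition of all the flows in a fixed order, with independent times. Define
$$W_{k+1}=\{z:\sigma_t(z)\in W_k\text{ for some }t\}.$$
If regular functions $h$ define the complement of $W_k$, then the Taylor coefficients of $h(\sigma_t(z))$ at $t=0$ define the complement of $W_{k+1}$. These coefficients are regular in $z$, because the $V_S$ are algebraic. So the $W_k$ form an increasing chain of Zariski open sets. It stabilizes at some $W_k$, which is invariant under every flow and hence equals $W$.

Let $\rho_t$, $t\in\mathbb C^{qk}$, be the composition of $k$ copies of $\sigma$. For each $z\in W$, the set of $t$ with $\rho_t(z)\notin W_0$ is a proper analytic subset. Given a non-empty analytic subset $B\subset W$, choose a point in each of its countably many irreducible components. By Baire's theorem, a single $\rho_t$ moves all these points into $W_0$. Then $B\setminus\rho_t^{-1}(W_0)$ is analytic of smaller dimension than $B$. Starting from $B=W$, we reach the empty set in finitely many steps. ∎

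## 4. Proofs of Theorem C and Corollary D

*Proof of Theorem C.* Let $f\in\Gamma_0$. Call a section $ga_j^{\pm1}g^{-1}$ with $g\in\mathcal C_0$ a *letter*. By Proposition 2.1, every element of $\mathcal C_0$ is a product of letters.

By Burnside's theorem, finitely many elements of $\operatorname{Ad}G$ span $\operatorname{End}\mathfrak g$. Apply the cut-off construction to the corresponding constant maps, for each family $\Lambda_k$. This gives $h_1,\dots,h_s\in\mathcal C_0$ such that the $\operatorname{Ad}h_i(x)$ span $\operatorname{End}(\operatorname{Lie}\mathcal G_x)$ for every $x$.

Write each $h_i$ as a product of letters, list these letters in reverse order, and concatenate the lists. Repeat the resulting list three times to obtain letters $b_1,\dots,b_n$. In each third of this list, every $h_i$ occurs as some $b_S$.

Put $p_i=b_i\cdots b_1$ and $c_i=p_{i-1}^{-1}b_ip_{i-1}$. The $c_i$ are letters, and $c_1\cdots c_i=p_i$. Write $p_n^{-1}f=c_{n+1}\cdots c_m$ as a product of letters. We obtain
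$$f=\prod_{i=1}^mg_i\,a_i'\,g_i^{-1},\qquad g_i\in\mathcal C_0,\quad a_i'\in\{a_1^{\pm1},\dots,a_l^{\pm1}\},\tag{4.1}$$
and $(a'(x),g(x))$ is rich for every $x$.

Since $W$ is invariant under $\operatorname{Aut}G$, the space
$$Z=\Big\{(x,\gamma):\ \gamma\in\mathcal G_x^m,\ \ (a'(x),\gamma)\in W,\ \ \prod_i\gamma_ia_i'(x)\gamma_i^{-1}=f(x)\Big\}$$
is well defined. In a local holomorphic trivialization, $Z\to X$ is the pull-back of $\pi|_W$ by $(a',f)$. By Lemma 3.2 it satisfies the hypothesis of (T1), and $g$ is a continuous section. So $g$ is homotopic to a holomorphic section. The components of that section lie in $\Gamma_0$ and satisfy (4.1). ∎

*Proof of Corollary D.* Recall that a holomorphic vector bundle on $X$ is generated by finitely many global sections.

(1) We may assume that the rank is at least $2$. Let $v$ run over a finite generating set of $V$, and let $\lambda,\mu$ run over one of $V^*$. The transvections
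$$\mathrm{id}+v\otimes\big(\mu(v)\lambda-\lambda(v)\mu\big)$$
are nowhere simultaneously trivial, and a non-trivial unipotent element is non-central. Transvections are closed under inversion and conjugation, so Theorem C applies. If there were no uniform bound, a disjoint union of examples requiring more and more factors would have no factorization at all.

(2) Let $\xi_j$ generate $\operatorname{Lie}\mathcal G$. If $\exp\xi$ and $\exp(\sqrt2\,\xi)$ are both central, then $\operatorname{ad}\xi$ is diagonalizable with all eigenvalues zero, so $\xi=0$. Apply Theorem C to the sections $\exp\xi_j$ and $\exp(\sqrt2\,\xi_j)$.

(3) Sufficiency is Theorem C. For necessity, factor the finitely many sections used in (2) into unipotent sections. ∎

## 5. The upper bound for $\mathrm{SL}_2$

In this section $G=\mathrm{SL}_2(\mathbb C)$, and its elements are written $g=\begin{pmatrix}a&b\\c&e\end{pmatrix}$. Put
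$$M(x)=\begin{pmatrix}x&-1\\1&0\end{pmatrix},\qquad\Psi_n:\mathbb C^n\to G,\quad\Psi_n(x)=M(x_1)\cdots M(x_n).$$
Then
$$\Psi_K(x)=\begin{pmatrix}1&x_1\\0&1\end{pmatrix}\begin{pmatrix}1&0\\-x_2&1\end{pmatrix}\cdots\,M(0)^K.$$
So factoring $f$ into $K$ alternating factors is the same as lifting $fM(0)^K$ through $\Psi_K$.

**Proposition 5.1.** *Let $K\ge4$, let $X$ be a Stein space of dimension at most $K-3$, and let $f:X\to G$ be holomorphic and null-homotopic. If $K$ is odd, assume also that $\dim\{e\circ f=0\}\le K-4$. Then $f$ lifts holomorphically through $\Psi_K$.*

### 5.1 Fibres and critical points

Define the continuants by $P_{-1}=0$, $P_0=1$ and
$$P_n(x_1,\dots,x_n)=x_1P_{n-1}(x_2,\dots,x_n)-P_{n-2}(x_3,\dots,x_n).\tag{5.1}$$
The first column of $\Psi_n$ is $(P_n,P_{n-1})$, with arguments as in (5.1). Each $P_n$ is affine in each variable. The value $P_n(0)$ is $0$ for odd $n$ and $(-1)^{n/2}$ for even $n$. Put $Y_n(s)=\{P_n=s\}$.

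*The polynomial $P_n$ has no critical point for odd $n$, and only the origin for even $n$.* Indeed, $P_{n-1}$ and $P_{n-2}$ have no common zero. So by (5.1), for $n\ge2$ a point is critical exactly when $P_{n-1}=0$, $x_1=0$, and $(x_3,\dots,x_n)$ is critical for $P_{n-2}$. Now use induction.

*The critical set of $\Psi_K$ is $\{x_2=\dots=x_{K-1}=0\}$.* To see this, let $v_i$ be the first column of $M(x_1)\cdots M(x_i)$. Then $(\partial_i\Psi_K)\Psi_K^{-1}$ is a non-zero nilpotent matrix with image $\mathbb Cv_{i-1}$. Such matrices span $\mathfrak{sl}_2$ exactly when at least three different lines occur. Consecutive $v_i$ are independent and $v_i=x_iv_{i-1}-v_{i-2}$, which proves the claim.

For $s\in\mathbb C$ put $H_s=\{a=s\}\subset G$, and put $H_*=\{a\ne0\}$. For $s\ne0$ put $J_s=\{a=0,\ c=s\}\cong\mathbb C$. We have
$$M(x)^{-1}g=\begin{pmatrix}c&e\\xc-a&xe-b\end{pmatrix},\tag{5.2}$$
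$$M(x)^{-1}gM(x')^{-1}=\begin{pmatrix}-e&c+ex'\\b-xe&xc-a+(xe-b)x'\end{pmatrix}.\tag{5.3}$$
For $s\ne0$, formula (5.2) gives isomorphisms
$$H_0\times\mathbb C\to H_*,\qquad(H_s\cap\{c\ne0\})\times\mathbb C\to H_*,\qquad J_s\times\mathbb C\to H_s,$$
and a trivial $\mathbb C$-bundle $(H_s\cap\{c=0\})\times\mathbb C\to J_{-s}$. For fixed $g$, formula (5.3) gives an isomorphism $\mathbb C^2\to H_{-e}$ if $e\ne0$, and a trivial $\mathbb C$-bundle $\mathbb C^2\to J_b$ if $e=0$. We call these the *peeling maps*.

In particular, as spaces over $G$,
$$\Psi_K^{-1}\{e\ne0\}\cong\{(g,y):e\neq0,\ P_{K-2}(y)=-e\},\qquad y=(x_2,\dots,x_{K-1}),\tag{5.4}$$
$$\Psi_K^{-1}\{e=0\}\cong\{(g,y,x_1):e=0,\ P_{K-3}(y)=b\},\qquad y=(x_3,\dots,x_{K-1}).\tag{5.5}$$

Let $2k$ be the even number among $K-2$ and $K-3$, and put $s_0=P_{2k}(0)$. The critical points of $\Psi_K$ are the points $y=0$ in whichever of these two families has $y\in\mathbb C^{2k}$. So the set of critical values is
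$$\Sigma=\{e=-s_0\}\cong\mathbb C^2\quad(K\text{ even}),\qquad\Sigma=\{e=0,\ b=s_0\}\cong\mathbb C\quad(K\text{ odd}).$$
Let $E\subset\mathbb C^K$ be the set of regular points of $\Psi_K$.

### 5.2 Comparison with the loop space

For $A\subset G$, put $Z_n(A)=\Psi_n^{-1}(A)$. Let $\hat Z_n(A)$ be the space of pairs $(x,\gamma)$, where $x\in\mathbb C^n$ and $\gamma$ is a path in $G$ from $\Psi_n(x)$ to a point of $A$. The end point makes $\hat Z_n(A)$ a fibre bundle over $A$, with fibre homotopy equivalent to $\Omega G\simeq\Omega S^3$. Constant paths give an inclusion
$$\kappa_n(A):Z_n(A)\to\hat Z_n(A).$$

Suppose that $A\times\mathbb C\to A'$ is a peeling map. Forgetting $x_1$ and translating the path by $M(x_1)^{-1}$ gives maps $Z_n(A)\to Z_{n-1}(A')$ and $\hat Z_n(A)\to\hat Z_{n-1}(A')$ that commute with the inclusions. Both are pull-backs of the peeling map, so both are homotopy equivalences. The same holds for the two-sided peeling (5.3). Writing $\sim$ for the resulting equivalence of maps, we get, for $s\neq0$,
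$$\kappa_n(H_0)\sim\kappa_{n-1}(H_*)\sim\kappa_n(H_s\cap\{c\ne0\}),\qquad\kappa_n(H_s\cap\{c=0\})\sim\kappa_{n-2}(H_{-s}),\tag{5.6}$$
$$\kappa_K(\{g\})\sim\kappa_{K-2}(H_{-e})\ \text{ if }e\ne0,\qquad\kappa_K(\{g\})\sim\kappa_{K-3}(H_b)\ \text{ if }e=0.\tag{5.7}$$

For $s\ne0$ the set $H_s$ is contractible, so $\kappa_n(H_s)$ is, up to homotopy, a map $Y_n(s)\to\Omega S^3$.

**Lemma 5.2.** *Let $n\ge1$ and $s\notin\{0,P_n(0)\}$. Then $\kappa_n(H_s)$ is $n$-connected for odd $n$ and $(n-1)$-connected for even $n$. Its homotopy fibre is connected and simple.*

*Proof.* Put $R^n_i(A)=H_i(\hat Z_n(A),Z_n(A);\mathbb Z)$.

Let $A\subset G$ be a complex submanifold such that $Z_n(A)$ is a manifold. Let $A'=\{h=0\}\subset A$, where $h$ is holomorphic and $0$ is a regular value both of $h$ and of $h\circ\Psi_n|_{Z_n(A)}$. The Thom isomorphisms for $Z_n(A')\subset Z_n(A)$ and $\hat Z_n(A')\subset\hat Z_n(A)$ are compatible, because both Thom classes are pulled back by $h$ from $H^2(\mathbb C,\mathbb C\setminus0)$. This gives a long exact sequence
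$$\cdots\to R^n_i(A\setminus A')\to R^n_i(A)\to R^n_{i-2}(A')\to R^n_{i-1}(A\setminus A')\to\cdots.\tag{5.8}$$

*Step 1: the open set $H_*$.* Take $A=G$ and $h=a$. Since $R^n_*(G)=0$, (5.8) and (5.6) give
$$R^n_i(H_*)\cong R^n_{i-1}(H_0)\cong R^{n-1}_{i-1}(H_*).$$
The space $Z_0(H_*)$ is a point and $\hat Z_0(H_*)$ is connected. Hence
$$R_i^n(H_*)=0\qquad(i\le n).\tag{5.9}$$

*Step 2: odd $n$.* For $\lambda\in\mathbb C^*$,
$$\Psi_n(\lambda x_1,\lambda^{-1}x_2,\dots,\lambda x_n)=\operatorname{diag}(\lambda,1)\,\Psi_n(x)\operatorname{diag}(1,\lambda^{-1}).$$
This action identifies the pair $(\hat Z_n,Z_n)$ over $H_*$ with $\mathbb C^*$ times the pair over $H_s$. By (5.9), $R^n_i(H_s)=0$ for $i\le n$.

*Step 3: even $n$.* First, for any $n\ge2$, the manifold $Y_n(s)$ meets $\{P_{n-1}=0\}$ transversally. At a common point we have $P_{n-2}=-s\notin\{0,P_{n-2}(0)\}$ and $dP_n=x_1dP_{n-1}-dP_{n-2}$. Here $dP_{n-2}$ is non-zero and does not involve $dx_2$, whereas the coefficient of $dx_2$ in $dP_{n-1}$ is $-s\neq0$.

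So (5.8) applies with $A=H_s$ and $h=c$. By (5.6) it gives an exact sequence
$$R^{n-1}_i(H_*)\to R^n_i(H_s)\to R^{n-2}_{i-2}(H_{-s}).$$
By (5.9) and induction from the trivial case $n=0$, we get $R^n_i(H_s)=0$ for even $n$ and $i\le n-1$.

*Step 4: fundamental groups.* Let $n\ge3$. The smooth divisor
$$\Delta=Y_n(s)\cap\{P_{n-1}=0\}\cong\mathbb C\times Y_{n-2}(-s)$$
is non-empty. Forgetting $x_1$ identifies $Y_n(s)\setminus\Delta$ with $\mathbb C^{n-1}\setminus Y_{n-1}(0)$. The hypersurface $Y_{n-1}(0)\cong\{P_{n-2}\ne0\}$ is smooth and connected, so the fundamental group of its complement is normally generated by any one meridian. By transversality, a meridian of $\Delta$ projects to such a meridian. Hence $Y_n(s)$ is connected and simply connected.

Since $\Omega S^3$ is simply connected, Whitehead's theorem gives the asserted connectivity for $n\ge3$. For $n=1,2$ it is immediate, because $Y_1(s)$ is a point and $Y_2(s)\cong\mathbb C^*$.

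Finally, the homotopy fibre is a principal $\Omega^2S^3$-fibration over $Y_n(s)$. If $Y_n(s)$ is simply connected, its fundamental group comes from the acting space $\Omega^2S^3$, and so acts trivially on all homotopy groups. For $n=2$ the homotopy fibre is $S^1\times\Omega^2S^3$ up to homotopy. ∎

### 5.3 Proof of Proposition 5.1

**Reduction to a continuous lift.** The pull-back $f^*E\to X$ is a submersion. Stratify $X$ so that on each stratum $e\circ f$ vanishes either identically or nowhere. In the models (5.4) and (5.5), with $P$ the relevant continuant, consider the fields
$$(\partial_iP)\,\partial_{y_j}-(\partial_jP)\,\partial_{y_i},$$
together with $\partial_{x_1}$ in (5.5). These are the fields used in [IK1, IK2]. They are complete because $P$ is affine in each variable. They preserve the critical set and span the vertical tangent spaces outside it. By (T1), it suffices to lift $f$ continuously to $E$.

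A null-homotopy of $f$ gives a lift $\sigma:X\to\hat Z_K(G)$ of $f$. A *solution* over a subset of $X$ is a continuous lift of $f$ to $E$ on that subset, together with a homotopy from it to $\sigma$ through lifts to $\hat Z_K(G)$.

By (T4) and Noetherian induction, there are closed algebraic subsets
$$\Sigma=G_0\subset G_1\subset\dots\subset G_q=G$$
such that $\Psi_K$ is a fibre bundle over each $G_j\setminus G_{j-1}$, and each of these differences lies in $\{e=0\}$ or in $\{e\ne0\}$. Put $X_j=f^{-1}(G_j)$, and triangulate $X$ with the $X_j$ as subcomplexes. We construct a solution over $X_j$ by induction on $j$.

**The first step.** Over the contractible set $\Sigma$, the space $E$ is a product. Its fibre $F$ is $Y_{2k}(s_0)\setminus\{0\}$, multiplied by $\mathbb C$ if $K$ is odd. So it suffices to show that every map $X_0\to\Omega S^3$ lifts, up to homotopy, through the comparison map $F\to\Omega S^3$.

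We have
$$\Psi_{2k}(1,y_1+1,y_2,\dots,y_{2k-1})=\begin{pmatrix}1&0\\1&1\end{pmatrix}\Psi_{2k-1}(y),$$
and left multiplication by this constant matrix preserves $H_{s_0}$. This embeds $Y_{2k-1}(s_0)$ in $Y_{2k}(s_0)\setminus\{0\}$, compatibly with the comparison maps. By Lemma 5.2, the map $Y_{2k-1}(s_0)\to\Omega S^3$ is $(2k-1)$-connected. For either parity of $K$, our hypotheses give $\dim X_0\le2k-1$. The required lift therefore exists by (T3).

**The inductive step.** A solution over $X_{j-1}$ extends to a neighbourhood: the lift extends because $E\to G$ is a submersion, and the homotopy extends because $\hat Z_K(G)\to G$ is a fibration. After subdivision, we may assume it is defined on a closed regular neighbourhood $B$ of $X_{j-1}$ in $X_j$.

Put $S=X_j\setminus X_{j-1}$. Solutions over $S$ are the sections of a fibration whose fibre at $x$ is a homotopy fibre of $\kappa_K(\{f(x)\})$. Put $r=K-4$ if $K$ is odd and $e\circ f=0$ on $S$, and $r=K-3$ otherwise. By (5.7) and Lemma 5.2, the fibres are connected, simple and $(r-1)$-connected. By hypothesis, $\dim_{\mathbb C}S\le r$.

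The obstructions to extending the solution lie in
$$H^{i+1}(S,S\cap B;\mathcal L_i),\qquad i\ge r,$$
where $\mathcal L_i$ is the local system of $i$-th homotopy groups of the fibres.

Let $\mathcal F_i$ be the extension of $\mathcal L_i$ by zero to $X_j$. The neighbourhood $B$ is the mapping cylinder of a proper map from its frontier to $X_{j-1}$. The sheaf $\mathcal F_i$ is zero on $X_{j-1}$ and constant along each half-open cylinder line, so $H^*(B;\mathcal F_i)=0$. By excision, the obstruction group equals $H^{i+1}(X_j;\mathcal F_i)$. It vanishes by (T3), since $i+1>\dim_{\mathbb C}S$. Thus the solution extends over $X_j$. ∎

## 6. Proof of Theorem A

**The group $\mathrm{SL}_2$.** We must lift every null-homotopic holomorphic $f$ through $\Psi_K$. If $K$ is even, Proposition 5.1 applies directly.

If $K$ is odd, then $X$ is normal and $K=d+3$. We may assume that $X$ is connected, hence irreducible. If $e\circ f\not\equiv0$, its zero set has dimension at most $K-4$, and Proposition 5.1 applies. If $e\circ f\equiv0$, then by (5.5) we need only solve $P_{K-3}(y)=b\circ f$. Choose constants $y_2,\dots,y_{K-3}$ at which $P_{K-4}\ne0$, and solve (5.1) for $y_1$.

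**General groups.** A null-homotopic map has a null-homotopic holomorphic lift to the universal cover of $G$, and that cover is a product of simple groups. So we may assume that $G$ is simple, simply connected and of rank at least $2$.

Put $R=\mathcal O(X)$, so that $G(R)$ is the group of holomorphic maps $X\to G$. The subgroup $E(R)\subset\Gamma_0$ is normal by (T5), and it contains a non-central constant. Theorem C gives
$$E(R)=\Gamma_0.$$

To count the factors we use Tavgen's rank reduction (see [HK, §2]). Let
$$\Pi=U^+(R)U^-(R)\cdots\qquad(K\text{ factors}),$$
and let $\Pi_2$ be the corresponding subset of $\mathrm{SL}_2(R)$. We have just shown that $\Pi_2$ consists of all null-homotopic maps, so it is a group.

Let $\alpha$ be a simple root, with associated homomorphism $\phi_\alpha:\mathrm{SL}_2\to G$. Write $U^\pm=U_{\pm\alpha}V^\pm$, where $V^\pm$ are the unipotent radicals of the corresponding opposite parabolic subgroups. Both are normalized by $\phi_\alpha(\mathrm{SL}_2)$. Hence
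$$\Pi=\phi_\alpha(\Pi_2)\cdot V^+(R)V^-(R)\cdots.$$
So $\Pi$ is stable under left multiplication by $U_{\pm\alpha}(R)$. As $\alpha$ runs over the simple roots, these groups generate $E(R)$. Therefore $\Pi=E(R)=\Gamma_0$. ∎

## 7. Proof of Theorem B

The cases $d=1,2$ are in [IK2]. Let $d\ge3$ and put $k=\lfloor d/2\rfloor$. We construct null-homotopic holomorphic maps that do not lift through $\Psi_K$, even continuously. Cohomology has rational coefficients.

Let $Q_k$ be the variety of idempotent $(k+1)\times(k+1)$ matrices of rank one. It is smooth and affine of dimension $2k$, and it deformation retracts onto the set $L\cong\mathbb{CP}^k$ of Hermitian ones.

There is a map from the suspension of $L$ to $S^3=\mathrm{SU}(2)$ that is non-zero on $H^3$. To construct it, start with the identity on the bottom cell. The obstruction to extending over each further cell lies in a finite group $\pi_{2j}(S^3)$, and is killed by replacing the map by a pointwise power.

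Given $g_0\in G$, translation turns this into a map $L\times[0,1]\to G$ equal to $g_0$ at both ends. Extend it to $Q_k\times\mathbb C$ by retraction, and apply (T1) with interpolation. We obtain a holomorphic map $f:Q_k\times\mathbb C\to G$, equal to $g_0$ on $Q_k\times\{0,1\}$, such that
$$f^*:H^3(G,g_0)\to H^3(Q_k\times\mathbb C,\,L\times\{0,1\})\quad\text{is non-zero}.\tag{7.1}$$
It is null-homotopic, because its domain deformation retracts onto $Q_k\times\{0\}$.

**Lemma 7.1.** *Let $A\subset G$ be $\{g_0\}$ or a ball about $g_0$, and assume $H^{2k}(\Psi_K^{-1}A)=0$. Let $X\subset Q_k\times\mathbb C$ be a closed subvariety such that $H^2(Q_k\times\mathbb C)\to H^2(X)$ is onto. Suppose that $X$ contains disjoint graphs $L_0,L_1$ of continuous functions $L\to\mathbb C$, and that $f$ maps the straight homotopy from $L\times\{i\}$ to $L_i$ into $A$ for $i=0,1$. Then $f|_X$ has no continuous lift through $\Psi_K$.*

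*Proof.* Put $L'=L_0\cup L_1$, and let $\omega$ generate $H^3(G,A)$. By (7.1), $f^*\omega\ne0$ in $H^3(Q_k\times\mathbb C,L')$. Since $H^3(Q_k\times\mathbb C)=0$, it is the coboundary of a class in $H^2(L')$ that does not extend to $Q_k\times\mathbb C$. By hypothesis that class does not extend to $X$ either. So $f^*\omega\ne0$ in $H^3(X,L')$.

Since $\mathbb C^K$ is contractible, $\Psi_K^*\omega=\delta\theta$ for some $\theta\in H^2(\Psi_K^{-1}A)$. If $\tilde f$ were a lift, then $f^*\omega=\delta\eta$ with $\eta=\tilde f^*\theta\in H^2(L')$. But $\theta^k=0$, so $\eta^k=0$. On two copies of $\mathbb{CP}^k$ this forces $\eta=0$, a contradiction. ∎

**Odd dimension.** Let $d=2k+1$ and $K=d+2=2k+3$. Take $X=Q_k\times\mathbb C$, $L_i=L\times\{i\}$ and $A=\{g_0\}$, where $g_0\notin\Sigma$ has $e=0$. By (5.5), $\Psi_K^{-1}A\cong\mathbb C\times Y_{2k}(b)$. The variety $Y_{2k}(b)$ is affine of dimension $2k-1$, so its $H^{2k}$ vanishes. Lemma 7.1 applies.

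**Even dimension.** Let $d=2k\ge4$ and $K=d+2$. By (T4), choose a ball $A$ over which $\Psi_K$ is a trivial bundle, and let $g_0$ be its centre. The fibre is affine of dimension $K-3=2k-1$, so $H^{2k}(\Psi_K^{-1}A)=0$.

Embed $Q_k\times\mathbb C$ as a closed subvariety of an affine space, with $t(t-1)$ among the coordinates, where $t$ is the coordinate on $\mathbb C$. Let $X$ be a generic hyperplane section close to $\{t(t-1)=0\}$. It is a Stein manifold of dimension $d$. The Lefschetz theorem for generic hyperplane sections of smooth quasi-projective varieties [GM, Part II, §1.2] says that the pair $(Q_k\times\mathbb C,X)$ is $d$-connected. So restriction is an isomorphism on $H^2$.

By the implicit function theorem and compactness of $L$, the hyperplane can be chosen so that $X$ contains graphs $L_0,L_1$ as close as we wish to $L\times\{0\}$ and $L\times\{1\}$. Lemma 7.1 applies.

**Reducible spaces.** Let $d=2k\ge4$ and $K=d+3=2k+3$. Take $A$ and $L_i$ as in the odd case, and put
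$$X=(Q_k\times\{0,1\})\cup(Q_1\times\mathbb C),$$
where $Q_1\subset Q_k$ is the standard inclusion. This is a Stein space of dimension $d$. Since $H^1(Q_1)=0$ and $H^2(Q_k)\cong H^2(Q_1)$, the Mayer–Vietoris sequence gives $H^2(Q_k\times\mathbb C)\cong H^2(X)$. Lemma 7.1 applies again. ∎
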